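# The divisor function along thin norm forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula with a power saving for the divisor function along an incomplete norm form of degree $d$ in $n$ variables, whenever $d\le 2n+n/180$. Earlier results for irreducible forms stop at $d=2n$, the limit of the hyperbola method. The proof rests on an equidistribution theorem for unipotent orbits on Hilbert modular varieties whose exponent grows linearly with the degree.

## 1. Introduction and statement of results

Let $\tau$ be the divisor function, and let $F$ be an irreducible integral form of degree $d$ in $n$ variables. Consider
$$\sum_{0<|\mathbf x|\le X}\tau(|F(\mathbf x)|).\tag{1.1}$$
There are about $X^n$ terms, while the divisors that must be counted go up to $X^{d/2}$. If $d>2n$, most of the moduli involved divide no term at all. Any method that estimates each modulus separately therefore stops at $d=2n$.

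Even this boundary is delicate. For binary quartic forms, Daniel [5] found the leading term of (1.1). Leung and Pandey [8] recently obtained a power saving for $x_1^4+x_2^4$, a counterpart of Hooley's theorem [6] on $x^2+a$. Beyond the boundary, Matthiesen [11] has treated products of rational linear forms. To our knowledge, not even the leading term of (1.1) was known for any specific irreducible form with $d>2n$.

Here we treat a family of such forms. Let $K$ be a number field of degree $d$ with ring of integers $\mathcal O$. We say that a $\mathbb Q$-subspace of $K$ of dimension $k$ is *in general position* if any $k$ of the embeddings $K\to\mathbb C$ are linearly independent on it. If $K=\mathbb Q(\theta)$, the span of $1,\theta,\dots,\theta^{k-1}$ is in general position, by Vandermonde's determinant.

**Theorem 1.** *Suppose that*
$$2\le n\le d\le 2n+\frac n{180}.$$
*Let $\omega_1=1,\omega_2,\dots,\omega_n\in\mathcal O$ be a basis of a subspace $V$ in general position, and put*
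$$F(\mathbf x)=N_{K/\mathbb Q}(x_1\omega_1+\dots+x_n\omega_n).$$
*There is $\delta>0$ such that, for every bounded convex set $\mathcal R\subset\mathbb R^n$ and all $X\ge1$,*
$$\sum_{\substack{\mathbf x\in\mathbb Z^n\cap X\mathcal R\\ \mathbf x\ne0}}\tau(|F(\mathbf x)|)=\int_{X\mathcal R}\bigl(c_{-1}\log|F(\mathbf x)|+2c_0\bigr)\,d\mathbf x+O_{F,\mathcal R}(X^{n-\delta}).$$
*Here $c_{-1}>0$ and $c_0$ are given by the Laurent expansion*
$$\sum_{q\ge1}\frac{\rho(q)}{q^{n+s}}=\frac{c_{-1}}s+c_0+O(|s|),\qquad \rho(q)=\#\{\mathbf x\bmod q:\ q\mid F(\mathbf x)\}.$$

The range $d<2n$ is accessible to lattice point methods such as Maynard's Type I estimate [12], and we claim no novelty there. At $d=2n$ we obtain a power saving for every $n\ge2$. The case $K=\mathbb Q(\zeta_8)$, $n=2$ is the first theorem of [8].

The main point is the range $d>2n$. For example, the theorem applies to
$$N\bigl(x_1+x_2\theta+\dots+x_{180}\theta^{179}\bigr),\qquad\theta=2^{1/361}.$$
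We have not optimised the constant $1/180$. The method passes the boundary only when $n$ is large, and it says nothing about binary quintic forms.

Theorem 1 is deduced from the following result. Put $K_\infty=K\otimes\mathbb R$ and $G=\mathrm{SL}_2(K_\infty)$. Let $\Gamma(M)\subset\mathrm{SL}_2(\mathcal O)$ be the principal congruence subgroup of level $M$, and write
$$\mathsf u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \mathsf a(X)=\begin{pmatrix}X^{-1/2}&0\\0&X^{1/2}\end{pmatrix}.$$
The Sobolev norm $\mathcal S$ is defined in §2.

**Theorem 2.** *Let $U\subset K$ be a subspace in general position, of dimension $R$ and codimension $n$, where $2\le n\le R\le 3n/2$. Put $U_0=U\cap\mathcal O$. For $M,X\ge1$ and smooth $\phi:\Gamma(M)\backslash G\to\mathbb C$, we have*
$$\int_{(U\otimes\mathbb R)/MU_0}\phi(\mathsf u(b)\mathsf a(X))\,db=\int_{\Gamma(M)\backslash G}\phi+O\bigl(M^{2d}X^{-\eta+\varepsilon}\mathcal S(\phi)\bigr),$$
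*where both measures have mass one and*
$$\eta=\frac{25R-32n+16\lfloor 2R/3\rfloor}{684}\ \ge\ \frac d{1368}.$$

We shall take $U$ to be the orthogonal complement of $V$ for the trace form, so that $R=d-n$. Then
$$\eta>d-2n\qquad\text{whenever}\qquad 2n\le d\le 2n+n/180.\tag{1.2}$$
This is clear if $d=2n$. If $k=d-2n\ge1$, then $2052\,\eta\ge 11n+107k-32\ge2055k$.

Theorem 2 also applies to cusp forms. Let $K$ be totally real, and let $\sum_{\xi}\lambda(\xi)N(\xi)^{(w-1)/2}e(\operatorname{Tr}\xi z)$ be a holomorphic Hilbert cusp form of parallel weight $w$. Lifting it to $G$ gives
$$\sum_{\xi\in V}\lambda(\xi)N(\xi/X)^{(w-1)/2}e^{-2\pi \operatorname{Tr}\xi/X}\ll X^{d/2-\eta+\varepsilon},$$
where $\xi$ is totally positive. In the range (1.2), this saves a power over the effective number of terms $X^n$.

### 1.1. Sketch of proof and discussion of the method

As in [8], counting divisors amounts to counting pairs $\alpha,\beta\in\mathcal O$ with $\alpha\beta\in V$. In the hardest range both have size $X^{1/2}$. The count is the mean over $b\in U\otimes\mathbb R$ of
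$$\sum_{\alpha,\beta}e(\operatorname{Tr}b\alpha\beta)=X^{d/2}\phi(\mathsf u(b)\mathsf a(X)),$$
for an automorphic function $\phi$ that is typically of size one. We expect about $X^n$ solutions. When $d>2n$, this is less than the square root of the number of pairs.

For $d=2n$, any positive rate of equidistribution is enough. Leung and Pandey obtain their saving from a two-dimensional delta method and cubic Dedekind zeta functions. Polynomial rates for unipotent orbits are also the subject of work by Lindenstrauss, Mohammadi and Wang [9] and of the announcement [10], where the exponent is an unspecified constant depending on the space. For $d>2n$ we need an exponent larger than a given absolute constant. Each step of our argument must therefore save a fixed proportion of the dimension.

The orbit measure is invariant under $\mathsf u(U\otimes\mathbb Q_p)$ for every prime $p$. We use this at two split primes. At the first prime $m$, we follow Venkatesh [14] and replace $\phi$ by an average $\phi_m$ of $m^R$ translates. This function has $L^2$ norm about $m^{-R/2}$, but lives on a cover of degree about $m^{3d}$. It then suffices to show that the orbit is not too concentrated on that cover.

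At the second prime $p$, passing from $X/p$ to $X$ is a step of a walk on a Hecke graph. The neighbours of a point form $\mathbb P^1(\mathbb F_p)^d$. The walk moves to a random element of a set $g\overline U$, where $\overline U$ is the reduction of $U$ and $g\in\mathrm{SL}_2(\mathbb F_p)^d$. The previous position of the walk is $g\infty$. We prove that $g\overline U$ and $g'\overline U$ meet in a small set unless $g\infty$ and $g'\infty$ agree in most coordinates.

This gives two ways for the measure to spread. If few neighbours send mass to a point, it spreads because that point has $p^R$ successors. If many do, the point has far more than $p^{d/2}$ successors, and it spreads because the Hecke graph is an expander. Proposition 4.2 combines the two cases in one inequality.

The plan of flattening a measure and then using a spectral gap comes from Bourgain and Gamburd [2] and from [9]. Our use of pairwise intersections is Córdoba's $L^2$ argument [4]. The alternation between a local and a global graph resembles the zig-zag product [13].

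## 2. Notation

We identify $K\otimes\mathbb C$ with $\mathbb C^d$ through the embeddings, and write $|x|$ for the largest absolute value of a coordinate. A subspace of dimension $k$ is in general position exactly when every nonzero vector in its complex span has fewer than $k$ zero coordinates. We use the same definition for subspaces of $\mathbb F_p^d$.

If $V$ is in general position, so is its orthogonal complement $U$. Indeed, a nonzero vector of $U\otimes\mathbb C$ with at least $d-n$ zero coordinates would give a linear relation between at most $n$ embeddings on $V$.

We put $L=\bigoplus\mathbb Z\omega_i$ and identify $\mathbf x\in\mathbb R^n$ with $\sum x_i\omega_i$. Gothic letters denote nonzero integral ideals, and $e(x)=e^{2\pi ix}$.

A prime $p$ is *good* if it splits completely in $K$ and the subspace $\overline U=U_0/pU_0$ of $\mathcal O/p\mathcal O=\mathbb F_p^d$ is in general position. All but finitely many split primes are good.

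Fix a basis of the Lie algebra of $G$, acting by right differentiation. Then $\mathcal S(\phi)=\max_D\|D\phi\|_\infty$, where $D$ runs over monomials of degree at most $3d+1$ in this basis.

A smooth function on a Euclidean space is *controlled by* $\Omega\ge2$ if it is supported in the ball of radius $\Omega$ about the origin and its derivatives of order at most $A$ are bounded by $\Omega$. Here $A$ is a sufficiently large constant depending on $d$.

Implied constants may depend on $K$, $U$, the $\omega_i$ and $\varepsilon$. The letter $\delta$ denotes a small positive constant that may change from line to line.

Let $\mathcal X=\mathrm{SL}_2(K)\backslash \mathrm{SL}_2(\mathbb A_K)$, with its invariant probability measure. By strong approximation, functions on $\Gamma(M)\backslash G$ are functions of level $M$ on $\mathcal X$. For a split prime $p$ and $\ell\in\mathbb Z$, put
$$\mathcal K_\ell=\begin{pmatrix}\mathbb Z_p&p^{-\ell}\mathbb Z_p\\p^\ell\mathbb Z_p&\mathbb Z_p\end{pmatrix}\cap\mathrm{SL}_2(\mathbb Q_p).$$
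The group $\mathrm{SL}_2(\mathbb Q_p)^d$ acts on $\mathcal X$ on the right. We write $E_{\ell,i}$ for averaging over $\mathcal K_\ell$ in the $i$th factor, and $E_\ell=\prod_iE_{\ell,i}$.

Finally, for $R$ and $n$ as in Theorem 2, set
$$t=\Bigl\lfloor\frac{2R}3\Bigr\rfloor,\qquad \iota=R-\frac t2,\qquad\vartheta=\frac{32(\iota+n)}{57d},\qquad\gamma=R-\vartheta d=12\eta.\tag{2.1}$$
We have $R/2\le t\le n$. Hence $\iota\le 3R/4$ and $0<\vartheta<1/2$. We use the conjugate exponents
$$r=\frac2{1+\vartheta},\qquad r'=\frac2{1-\vartheta}.$$

## 3. Preliminary lemmas

### 3.1. Möbius images of a subspace

The first lemma is an analogue of the bound of Cilleruelo and Garaev [3] for points of a modular hyperbola in a box.

**Lemma 3.1.** *Let $\overline U\subset\mathbb F_p^d$ be in general position, with dimension $R$ and codimension $n$ as in Theorem 2. Let $g\in\mathrm{SL}_2(\mathbb F_p)^d$ act on $\mathbb P^1(\mathbb F_p)^d$, and suppose that exactly $j$ of its components fix $\infty$. Then*
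$$\#\{b\in\overline U:\ gb\in\overline U\}\ll_d p^{\iota_j},\qquad \iota_j=\max\Bigl(\iota,\frac{R-n+j}2\Bigr).$$

*Proof.* Call the set $Y$, and let $J=\{i:g_i\infty=\infty\}$. Choose a set $T$ of $t$ indices with $T\subset J$ or $J\subset T$. By Cauchy's inequality, at least $|Y|^2p^{-t}$ pairs $(b,b')\in Y^2$ agree on $T$.

Take such a pair with $b\ne b'$. Put $\Delta=b-b'$ and $\Delta^*=gb-gb'$, both of which lie in $\overline U$. Let $Z\supset T$ be the set of zero coordinates of $\Delta$, so that $|Z|<R$. Put $u=|Z\cup J|$. Prescribing $k$ coordinates of an element of $\overline U$ leaves at most $p^{(R-k)_+}$ choices. For fixed $Z$ we therefore have the following bounds.

- There are at most $p^{R-|Z|}$ choices of $\Delta$.
- The vector $\Delta^*$ vanishes on $Z$. On $J$ it is determined by $\Delta$, because $g_i$ is affine there. This leaves at most $p^{(R-u)_+}$ choices.
- For $i\notin Z\cup J$, let $(c_i,e_i)$ be the bottom row of $g_i$. Then $c_i\Delta_i^*\neq0$ and
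$$\Delta_i=\Delta_i^*(c_ib_i+e_i)\bigl(c_i(b_i-\Delta_i)+e_i\bigr).$$
So $b_i$ takes at most two values. This leaves at most $2^dp^{(u-n)_+}$ choices of $b$.

The total exponent is $R-|Z|+\max(R-u,R-n,u-n)$. We have $u\ge|Z|\ge t$, $t\le n$ and $u-|Z|\le(j-t)_+$. So the exponent is at most $\max(2R-2t,\ R-n+j-t)$. Adding the diagonal pairs gives
$$|Y|^2\ll p^t|Y|+p^{2R-t}+p^{R-n+j}.$$
Since $t\le\iota$, the lemma follows. ∎

### 3.2. The spectral gap

We use the theorem of Blomer and Brumley [1]: over any number field, the Satake parameters of a unitary cuspidal representation of $\mathrm{GL}_2$ at an unramified prime $\mathfrak p$ have absolute value at most $N\mathfrak p^{7/64}$.

**Lemma 3.2.** *Let $p$ split completely. On the functions of mean zero in $L^2(\mathcal X)$,*
$$\|E_{\ell+1,i}E_{\ell,i}\|\le2p^{-25/64}.$$
*If $b\in\mathbb Z_p^\times$ and $\mathsf u(b/p)$ acts in the $i$th factor, then on the same space*
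$$\|E_{0,i}\mathsf u(b/p)E_{0,i}\|\ll p^{-25/32}.$$

*Proof.* The groups $\mathcal K_\ell$ and $\mathcal K_{\ell+1}$ stabilise adjacent vertices of the $(p+1)$-regular tree. In an irreducible representation with Satake parameters $p^{\pm z}$, the operator $E_{\ell,i}E_{\ell+1,i}E_{\ell,i}$ therefore acts on a $\mathcal K_\ell$-fixed vector by
$$\frac{p\,(p^z+p^{-z})^2}{(p+1)^2}.$$
The residual spectrum of $\mathrm{SL}_2$ consists of the constants, and the continuous spectrum is tempered. Every cuspidal representation occurs in the restriction of a cuspidal representation of $\mathrm{GL}_2$ [7]. Thus $|\Re z|\le7/64$, which gives the first bound.

The second bound follows from the first and the identity
$$(p+1)E_{0,i}E_{1,i}E_{0,i}=E_{0,i}+pE_{0,i}\mathsf u(b/p)E_{0,i}.\qquad∎$$

### 3.3. Local densities and lattice points

Put $\varrho(\mathfrak a)=[L:L\cap\mathfrak a]^{-1}$ and $\sigma=1/(8d)$.

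**Lemma 3.3.** *The sum of $\varrho(\mathfrak b)N\mathfrak b^{\sigma}$ over ideals of squarefull norm converges. Moreover,*
$$\sum_{\mathfrak a}\frac{\varrho(\mathfrak{ab})}{N\mathfrak a^s}=\zeta_K(1+s)H_{\mathfrak b}(s),\qquad\sum_q\frac{\rho(q)}{q^{n+s}}=\zeta_K(1+s)H(s),$$
*where $H_{\mathfrak b}$ and $H$ are holomorphic in $\Re s\ge-\sigma$ and satisfy $H_{\mathfrak b}\ll N\mathfrak b$ and $H\ll1$ there. Also $H(0)>0$.*

*Proof.* The function $\varrho$ is multiplicative on ideals of coprime norms. Since $1\in L$, we have $\varrho(\mathfrak a)\le N\mathfrak a^{-1/d}$, and $\varrho(\mathfrak a)=1/p$ if $N\mathfrak a=p$.

The embeddings of $K$ are distinct on $V$, so $L$ generates an order. Let $p$ be prime to the index of this order, and let $N\mathfrak a=p^j$. If the image of $L$ in $\mathcal O/\mathfrak a$ has order $p$, it is generated by $1$. It is then a subring, and hence all of $\mathcal O/\mathfrak a$. So $\varrho(\mathfrak a)\le p^{-2}$ when $j\ge2$. Combining the two upper bounds gives, for all $p$,
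$$\varrho(\mathfrak a)\ll p^{-3/2-2\sigma j}\qquad(N\mathfrak a=p^j,\ j\ge2).$$
There are at most $(j+1)^d$ ideals of norm $p^j$, so the first assertion follows.

Let $a(p)$ be the number of ideals of norm $p$. For $p\nmid N\mathfrak b$ and $\Re s\ge-\sigma$, the Euler factor of the first series is $1+a(p)p^{-1-s}+O(p^{-3/2})$. The remaining factors are $O(1)$.

The second series has Euler factors of the same shape. For $\rho(p)$ this follows by inclusion and exclusion. For $j\geq2$, if $p^j\mid N(v)$, then $v$ has an ideal divisor of norm $p^i$ with $j\le i<j+d$. Comparison with the Euler product of $\zeta_K$ completes the proof. ∎

**Lemma 3.4.** *Let $\Lambda\subset\mathbb R^n$ be a lattice with first minimum $\lambda$, and let $W$ be controlled by $\Omega$. For any $\mathbf x_0$,*
$$\sum_{\mathbf x\in\mathbf x_0+\Lambda}W(\mathbf x/X)=\frac{X^n}{\det\Lambda}\int W+O\bigl(\Omega^{O(1)}(1+X/\lambda)^{n-1}\bigr).$$

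*Proof.* Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima. The sum has $O(\prod(1+\Omega X/\lambda_i))$ terms, and $\det\Lambda\asymp\prod\lambda_i$. If $\lambda_n>X$, the sum and the main term are both within the stated error. Otherwise, tile $\mathbb R^n$ by fundamental domains of diameter $O(\lambda_n)$. The error is then $O(\Omega^{O(1)}X^{n-1}\lambda_n/\det\Lambda)$. ∎

## 4. Setup for the proof of Theorem 2

Define a probability measure $\nu$ on $\mathcal X$ by
$$\nu(\phi)=\int_{(U\otimes\mathbb A_{\mathbb Q})/U}\phi(\mathsf u(b)\mathsf a(X))\,db.$$
For $\phi$ of level $M$, this is the left side of Theorem 2. Since $\mathsf a(X)$ is archimedean, $\nu$ is invariant under $\mathsf u(U\otimes\mathbb Q_p)$ for every $p$.

We need three propositions. For a good prime $m\nmid M$, put
$$\phi_m(x)=m^{-R}\sum_{b\in U_0/mU_0}\phi(x\,\mathsf u(b/m)),$$
where $\mathsf u(b/m)$ acts only at the places above $m$. Then $\nu(\phi_m)=\nu(\phi)$.

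**Proposition 4.1.** *There is a subgroup of $\mathrm{SL}_2(\mathbb Z_m)^d$ of index at most $m^{3d}$ that fixes every $\phi_m$. If $\phi$ has mean zero, then*
$$\|\phi_m\|_{r'}\ll m^{-R/r'}\|\phi\|_\infty.$$

Now let $p\nmid mM$ be another good prime, and use the notation $\mathcal K_\ell$, $E_\ell$ at $p$. For a function $f\ge0$ on $\mathcal X$, let $f_\ell$ be its average over $(\mathcal K_\ell\cap\mathcal K_{\ell-1})^d$. Put
$$h_\ell=\bigl(E_\ell(f_\ell^2)\bigr)^{1/2}.$$
Since $\mathcal K_\ell\cap\mathcal K_{\ell-1}$ has index $p+1$ in $\mathcal K_\ell$,
$$E_\ell f\le h_\ell\le(p+1)^{d/2}E_\ell f.\tag{4.1}$$
The next result is the main step of the paper.

**Proposition 4.2.** *Let $f\ge0$ be bounded, with $\int f=1$, and invariant under $\mathsf u(p^{-\ell}U_0)$ acting at $p$. Then*
$$\|h_\ell\|_r\ll_d p^{-\gamma/2}\|h_{\ell+1}\|_r+p^d.$$

We apply this to a smoothing of $\nu$. Let $\ell_0$ be the least integer with $p^{\ell_0}\ge X$. Make the following choices.

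- $\mathcal B\subset G$ is a fixed closed ball about the identity.
- $\mathcal H_p$ is an open normal subgroup of $\mathcal K_{\ell_0}^d$ contained in $\mathcal K_0^d$.
- $\mathcal H^p$ is the compact group, at the finite places not above $p$, given by level $M$ and by the subgroup of Proposition 4.1 at $m$. Its index in the standard maximal compact subgroup is at most $(mM)^{3d}$.

Let $f$ be the density of the average of the right translates of $\nu$ over $\mathcal B\times\mathcal H_p\times\mathcal H^p$. It is bounded because $\nu$ has compact support. It is invariant under $\mathsf u(p^{-\ell_0}U_0)$ because this group normalises $\mathcal H_p$.

**Proposition 4.3.** *For this $f$, we have $\|E_{\ell_0}f\|_\infty\ll p^d(mM)^{3d}$.*

### 4.1. Proof of Theorem 2

We may assume that $\int\phi=0$, that $X$ is large and that $M\le X$. By Chebotarev's theorem, there are distinct good primes, not dividing $M$, with
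$$p\asymp X^{\varepsilon},\qquad m\asymp X^{\gamma r'/(6d)}.$$
Then $\ell_0\ll_\varepsilon1$. Proposition 4.3, the identity $\int f=1$ and (4.1) give
$$\|h_{\ell_0}\|_r\ll p^{2d}(mM)^{3d/r'}.$$
Apply Proposition 4.2 with $\ell=\ell_0-1,\dots,0$. We obtain
$$\|E_0f\|_r\le\|h_0\|_r\ll p^{2d}\bigl(1+X^{-\gamma/2}(mM)^{3d/r'}\bigr)\ll(pM)^{2d}.$$

Each $D\phi$ has mean zero, and $D(\phi_m)=(D\phi)_m$ is invariant under $\mathcal K_0^d\times\mathcal H^p$. Sobolev's inequality on $\mathcal B$ therefore gives
$$|\nu(\phi)|\le\nu(|\phi_m|)\ll\sum_{\deg D\le3d+1}\int_{\mathcal X}E_0f\cdot|(D\phi)_m|.$$
By Hölder's inequality and Proposition 4.1, this is
$$\ll(pM)^{2d}m^{-R/r'}\mathcal S(\phi)\ll(pM)^{2d}X^{-\gamma R/(6d)}\mathcal S(\phi).$$
Since $R\ge d/2$, we have $\gamma R/(6d)\ge\eta$. Renaming $\varepsilon$ proves the theorem. ∎

### 4.2. Structure of the paper

Section 5 proves Propositions 4.1 and 4.3, and §6 proves Proposition 4.2. In §7 we use Theorem 2 to count large ideal divisors. Small ideal divisors are counted in §8. In §9 we return to rational divisors and prove Theorem 1.

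## 5. Bounding $\phi_m$ and the initial density

*Proof of Proposition 4.1.* We have
$$\mathsf u(-y)\begin{pmatrix}a&b\\c&e\end{pmatrix}\mathsf u(y)=\begin{pmatrix}a-yc&b+y(a-e)-y^2c\\c&e+yc\end{pmatrix}.$$
This is integral for all $y\in m^{-1}\mathbb Z_m$ if $a\equiv e\equiv1\pmod m$ and $m^2\mid c$. These conditions define a subgroup of $\mathrm{SL}_2(\mathbb Z_m)$ of index less than $m^3$. Its $d$th power fixes $\phi_m$.

Next,
$$\|\phi_m\|_2^2=m^{-R}\sum_{b\in U_0/mU_0}\langle\mathsf u(b/m)\phi,\phi\rangle.$$
A nonzero $b$ has $w>n$ nonzero coordinates modulo $m$. There are $O(m^{w-n})$ such $b$ for each $w$. By Lemma 3.2, applied in each of those coordinates, the corresponding term is $O(m^{-25w/32}\|\phi\|_2^2)$. As $7d/32\le n$, we get
$$\|\phi_m\|_2^2\ll m^{-R}\|\phi\|_2^2.$$
Interpolating with $\|\phi_m\|_\infty\le\|\phi\|_\infty$ gives the result. ∎

*Proof of Proposition 4.3.* The function $E_{\ell_0}f$ is the mean over $b$ of the density obtained by pushing forward normalised Haar measure on
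$$\mathcal C_b=\mathsf u(b)\mathsf a(X)(\mathcal B\times\mathcal K_{\ell_0}^d\times\mathcal H^p).$$
This set has volume $\gg(mM)^{-3d}$. So it suffices to show that $\mathcal C_b\to\mathcal X$ has fibres of size $O(p^d)$.

Modulo $U$, we may suppose that the finite part of $b$ lies in $p^{-\ell_0}U_0\otimes\widehat{\mathbb Z}$ and that $|b_\infty|\ll p^{-\ell_0}\le1/X$. Then $\mathsf u(b_\infty)\mathsf a(X)=\mathsf a(X)\mathsf u(Xb_\infty)$, with $Xb_\infty$ bounded.

Suppose that $(g_{ij})\in\mathrm{SL}_2(K)$ maps one point of $\mathcal C_b$ to another. The finite places show that
$$g_{11},\ p^{\ell_0}g_{12},\ p^{-\ell_0}g_{21},\ g_{22}\in\mathcal O.$$
The infinite places show that $g_{11}$, $Xg_{12}$, $g_{21}/X$ and $g_{22}$ are bounded. Since $X\le p^{\ell_0}<pX$, there are $O(p^d)$ such matrices. ∎

## 6. The flattening inequality

This section proves Proposition 4.2. For $J\subset\{1,\dots,d\}$, write $j=|J|$ and
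$$\mathcal P_J=\prod_{i\in J}(\mathcal K_\ell\cap\mathcal K_{\ell+1})\times\prod_{i\notin J}\mathcal K_\ell.$$
Let $f^J$ be the average of $f$ over $\mathcal P_J$, and put $k_J=(E_\ell((f^J)^2))^{1/2}$. We use one local estimate and one global estimate.

**Lemma 6.1.** *Pointwise on $\mathcal X$,*
$$h_\ell^2\ll\sum_Jp^{\iota_j+n-R-j}k_J^2.$$

**Lemma 6.2.** *For each $J$,*
$$\|k_J\|_r\ll p^{\frac\vartheta2\left(j-\frac{25}{32}(d-j)\right)}\|h_{\ell+1}\|_r+p^{d/2}.$$

*Proof of Proposition 4.2.* Since $\iota_j\le R$, the two lemmas give
$$\|h_\ell\|_r\ll\max_jp^{\mathcal E(j)/2}\|h_{\ell+1}\|_r+p^d,$$
where
$$\mathcal E(j)=\iota_j+n-R-j+\vartheta j-\tfrac{25}{32}\vartheta(d-j).$$
This function of $j$ is convex, so its maximum is at an endpoint. We have $\iota_0=\iota$ and $\iota_d=R$. By (2.1),
$$\mathcal E(0)=\iota+n-R-\tfrac{25}{57}(\iota+n)=-\gamma,\qquad\mathcal E(d)=-R+\vartheta d=-\gamma.\qquad∎$$

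*Proof of Lemma 6.1.* Let $\mathcal K_\ell$ act on $\mathbb P^1(\mathbb F_p)$ through the surjection
$$\begin{pmatrix}a&b\\c&e\end{pmatrix}\longmapsto\begin{pmatrix}a&p^\ell b\\p^{-\ell}c&e\end{pmatrix}\bmod p.$$
The stabiliser of $0$ is $\mathcal K_\ell\cap\mathcal K_{\ell-1}$, and the stabiliser of $\infty$ is $\mathcal K_\ell\cap\mathcal K_{\ell+1}$. The element $\mathsf u(p^{-\ell}b)$ acts as translation by $b$.

Fix $x\in\mathcal X$, and let $\omega$ be the measure $f(xg)f(xg')\,dg\,dg'$ on $\mathcal K_\ell^d\times\mathcal K_\ell^d$. By the definitions,
$$h_\ell(x)^2=(p+1)^d\,\omega\{g0=g'0\}$$
and
$$k_J(x)^2=(p+1)^j\,\omega\{g_i\infty=g_i'\infty\text{ for all }i\in J\}.$$
The invariance of $f$ allows us to translate $g$ and $g'$ independently by $\overline U$. Hence
$$\omega\{g0=g'0\}=p^{-2R}\int\#\{(b,b')\in\overline U^2:\ gb=g'b'\}\,d\omega.$$
Split the integral according to the set $J=\{i:g_i\infty=g_i'\infty\}$, and apply Lemma 3.1 to $g'^{-1}g$. Since $d-2R=n-R$, the result follows. ∎

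*Proof of Lemma 6.2.* Put
$$\psi=f^Jk_J^{r-2}\|k_J\|_r^{1-r},$$
with $\psi=0$ where $k_J=0$. This function is nonnegative and $\mathcal P_J$-invariant, and
$$\int f^J\psi=\|k_J\|_r,\qquad\|E_\ell(\psi^2)\|_{r'/2}=1.$$
As $\mathcal P_J$ contains $(\mathcal K_{\ell+1}\cap\mathcal K_\ell)^d$, Cauchy's inequality on cosets of $\mathcal K_{\ell+1}^d$ gives
$$\|k_J\|_r=\int f_{\ell+1}\psi\le\int h_{\ell+1}\bigl(E_{\ell+1}(\psi^2)\bigr)^{1/2}.\tag{6.1}$$

The index of $\mathcal P_J$ in $\mathcal K_\ell^d$ is $(p+1)^j$, so $\psi^2\le(p+1)^jE_\ell(\psi^2)$. Put $q=r'/2=1/(1-\vartheta)$. Then
$$\int\psi^{2q}\le(p+1)^{j(q-1)}\int\psi^2\bigl(E_\ell(\psi^2)\bigr)^{q-1}=(p+1)^{j(q-1)}.$$
In other words, $\|\psi^2\|_{q}\le(p+1)^{\vartheta j}$.

Now consider the operator
$$T\varphi=E_{\ell+1}\prod_{i\notin J}E_{\ell,i}\,\varphi-\int\varphi.$$
Its norm on $L^1$ is at most $2$. Operators in different factors commute, so Lemma 3.2 bounds its norm on $L^2$ by $(2p^{-25/64})^{d-j}$. We have $1/q=(1-2\vartheta)+2\vartheta/2$. By the Riesz–Thorin theorem, its norm on $L^q$ is $O(p^{-25\vartheta(d-j)/32})$. Thus
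$$\|T(\psi^2)\|_{r'/2}\ll p^{\vartheta\left(j-\frac{25}{32}(d-j)\right)}.$$

The function $\psi^2$ is fixed by $E_{\ell,i}$ for $i\notin J$, and $\int\psi^2\le1$. Therefore
$$\bigl(E_{\ell+1}(\psi^2)\bigr)^{1/2}\le1+|T(\psi^2)|^{1/2}.$$
Insert this in (6.1) and use Hölder's inequality:
$$\|k_J\|_r\le\|h_{\ell+1}\|_1+\|h_{\ell+1}\|_r\,\|T(\psi^2)\|_{r'/2}^{1/2}.$$
By (4.1), the first term is at most $(p+1)^{d/2}$. ∎

This completes the proof of Theorem 2.

## 7. The balanced case

In this section $2n\le d\le5n/2$ and $U=V^\perp$. The automorphic function attached to the divisor function is unbounded in the cusps. We remove its growth by a vanishing condition on the weight, and recover the main term in §9.

### 7.1. Products in a subspace

**Proposition 7.1.** *Let $\Phi$ be a function on $K_\infty^2$, controlled by $\Omega$, such that for all $x,y$,*
$$\Phi(x,0)=\Phi(0,y)=0,\qquad\int_0^\infty\Phi(sx,y/s)\,\frac{ds}s=0.\tag{7.1}$$
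*Let $c:K^2\to\mathbb C$ be bounded by $1$, supported on $(M^{-1}\mathcal O)^2$ and periodic modulo $(M\mathcal O)^2$. If $1\le X_1\le X_2$ and $X=X_1X_2$, then*
$$\sum_{\alpha\beta\in V}c(\alpha,\beta)\,\Phi\Bigl(\frac\alpha{X_1},\frac\beta{X_2}\Bigr)\ll(M\Omega)^{O(1)}X_2^dX^{-\eta+\varepsilon}.$$

*Proof.* The sum is the mean value over $b\in U\otimes\mathbb R$ of
$$\Theta(b)=\sum_{\alpha,\beta}c(\alpha,\beta)\,\Phi\Bigl(\frac\alpha{X_1},\frac\beta{X_2}\Bigr)e(\operatorname{Tr}b\alpha\beta).$$
Put $M_1=M|\operatorname{disc}K|$, $\kappa=(X_2/X_1)^{1/2}\ge1$ and
$$\widehat\Phi(x,z)=\int_{K_\infty}\Phi(x,y)e(\operatorname{Tr}yz)\,dy.$$
Poisson summation in $\beta$ gives
$$\Theta(b)=X_2^d\sum_{\alpha,\xi}\widehat c(\alpha,\xi)\,\widehat\Phi\Bigl(\frac\alpha{X_1},X_2(b\alpha+\xi)\Bigr).$$
Here $\widehat c\ll M^d$ is supported on $(M_1^{-1}\mathcal O)^2$ and periodic modulo $(M_1\mathcal O)^2$. Thus $\Theta(b)=X_2^d\phi(\mathsf u(b)\mathsf a(X))$, where
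$$\phi(g)=\sum_{\mathbf v\in K^2}\widehat c(\mathbf v)\,\widehat\Phi(\kappa\mathbf vg).$$
This function is invariant under $\Gamma(M_1^2)$. By Theorem 2, it suffices to prove that $\int\phi=0$ and $\mathcal S(\phi)\ll(M\Omega)^{O(1)}$.

*The mean value.* The term $\mathbf v=0$ vanishes, since $\Phi(0,y)=0$. By Siegel's mean value theorem over $K$ [15], the mean of the other terms converges absolutely. Each residue class of $\mathbf v$ modulo $M_1$ then defines a $G$-invariant measure on the open orbit of $G$ in $K_\infty^2$, which is a multiple of Lebesgue measure. So $\int\phi$ is a multiple of $\int\widehat\Phi$. This vanishes because $\Phi(x,0)=0$.

*The Sobolev norm.* We have
$$s^d\widehat\Phi(sx,sz)=\int\Phi(sx,y/s)e(\operatorname{Tr}yz)\,dy.$$
Using polar coordinates and (7.1), we deduce that
$$\int_{K_\infty}\widehat\Phi(z\mathbf w)\,dz=0\tag{7.2}$$
for every $\mathbf w\in K_\infty^2$ that is nonzero at each place. The action of $G$ preserves this property. Hence each $D\phi$ has the same form as $\phi$, and it suffices to bound $|\phi(g)|$ using (7.2).

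By Minkowski's theorem, there is $\mathbf v_0\in\mathcal O^2\setminus\{0\}$ with $|\mathbf v_0g|\ll1$. After scaling by an element of $K^\times$, we may suppose that its coordinates generate one of a fixed set of ideal class representatives $\mathfrak c$. After multiplying by a unit, we may also suppose that $\mathbf w=\mathbf v_0g$ has length $\asymp\lambda$ at every place, for some $\lambda\ll1$.

First consider the $\mathbf v\notin K\mathbf v_0$ with $|\mathbf vg|\le T$, where $T\ge1$. The determinant $\det(\mathbf v,\mathbf v_0)$ is a nonzero element of $M_1^{-1}\mathcal O$ of size $O(\lambda T)$. It therefore takes $O((M_1\lambda T)^d)$ values. Two vectors with the same determinant differ by $z\mathbf v_0$, with $z\in(M_1\mathfrak c)^{-1}$ and $|z|\ll T/\lambda$. So there are $O((M_1T)^{2d})$ such vectors in all. By the decay of $\widehat\Phi$, the vectors outside $K\mathbf v_0$ contribute $(M\Omega)^{O(1)}$.

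The remaining terms are
$$\sum_{z\in(M_1\mathfrak c)^{-1}}\widehat c(z\mathbf v_0)\,W(\kappa\lambda z),\qquad W(z)=\widehat\Phi(z\mathbf w/\lambda).$$
The Schwartz seminorms of $W$ that we need are $\Omega^{O(1)}$, and $\int W=0$ by (7.2). Hence
$$\sum_{z\in z_0+\mathcal O}W(Yz)\ll\Omega^{O(1)}$$
for all $z_0$ and all $Y>0$. This follows from the decay of $W$ if $Y\ge1$, and from Poisson summation if $Y<1$. Splitting into classes modulo $M_1\mathcal O$ completes the proof. ∎

### 7.2. Ideal divisors

Call a function $\Psi(\mathbf x,y)$ on $\mathbb R^n\times\mathbb R$ *admissible* if it is controlled by $\Omega$ and vanishes when $\mathbf x=0$ or $y\le1/\Omega$. Call it *centred* if also
$$\int_0^\infty\Psi(\mathbf x,y)\,\frac{dy}y=0\qquad\text{for all }\mathbf x.$$
Define
$$S_{\mathfrak b}(\Psi,Q)=\sum_{v\in L\setminus\{0\}}\ \sum_{\mathfrak a:\ \mathfrak{ab}\mid v}\Psi\Bigl(\frac vX,\frac{N\mathfrak a}Q\Bigr).$$

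**Proposition 7.2.** *If $\Psi$ is centred and $1\le Q\le X^{d/2}$, then*
$$S_{\mathfrak b}(\Psi,Q)\ll(\Omega N\mathfrak b)^{O(1)}X^{d-\eta+\varepsilon}Q^{-1}.$$

*Proof.* We pass from ideals to elements as in [8]. By Dirichlet's unit theorem, there is a smooth function $\Xi$ on $K_\infty^\times$ with
$$\sum_{u\in\mathcal O^\times}\Xi(ux)=1.$$
We may take it to be invariant under positive scalars and supported where all coordinates have comparable size.

Fix an ideal class representative $\mathfrak c$, and consider the $\mathfrak a$ with $\mathfrak{ac}=(\alpha)$. The condition $\mathfrak{ab}\mid v$ says that $v=\alpha\beta$ with $\beta\in\mathfrak{bc}^{-1}$. Put $e_0=[V\cap\mathcal O:L]$. An element of $V$ lies in $L$ exactly when it lies in $L+e_0\mathcal O$. So let $c(\alpha,\beta)$ be the indicator function of
$$\alpha\in\mathfrak c,\qquad\beta\in\mathfrak{bc}^{-1},\qquad\alpha\beta\in L+e_0\mathcal O.$$
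It satisfies the conditions of Proposition 7.1 with $M=e_0N(\mathfrak{bc})$.

Extend $\Psi$ in its first variable from $V\otimes\mathbb R$ to $K_\infty$. To do so, multiply by a fixed bump function on a complementary subspace, equal to $1$ at the origin. Put
$$\Phi(x,y)=\Xi(x)\,\Psi\bigl(xy,\ |N(x)|/N\mathfrak c\bigr),$$
and let $\Phi=0$ when $x$ is not invertible. This function is controlled by $\Omega^{O(1)}$. It satisfies (7.1), because $\Psi$ is centred.

The contribution of our class is exactly the sum in Proposition 7.1 with $X_1=Q^{1/d}$ and $X_2=X/X_1$. The result follows. ∎

## 8. The unbalanced case

For small divisors we use the lattice point argument of Daniel [5] and Maynard [12]. Here any $2\le n\le d$ is allowed.

**Proposition 8.1.** *If $\Psi$ is centred and $1\le Q\le X^n$, then*
$$S_{\mathfrak b}(\Psi,Q)\ll(\Omega N\mathfrak b)^{O(1)}\bigl(X^nQ^{-\sigma}+X^{n-1+\varepsilon}Q^{1/n}\bigr).$$

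*Proof.* Apply Lemma 3.4 to each lattice $L\cap\mathfrak{ab}$. By Minkowski's theorem, its shortest vector has length at most $Y$, where $Y\ll(\Omega QN\mathfrak b)^{1/n}$. A nonzero $v\in L$ lies in $O(|v|^\varepsilon)$ ideals. Up to a factor $(\Omega N\mathfrak b)^{O(1)}$, the errors therefore total
$$\ll Q+X^{n-1}\sum_{0<|v|\le Y}|v|^{1-n+\varepsilon}\ll Q+X^{n-1}Y^{1+\varepsilon}.$$
This is acceptable, since $Q\le X^{n-1}Q^{1/n}$.

The main terms add up to
$$X^n\sum_{\mathfrak a}\varrho(\mathfrak{ab})\,w(N\mathfrak a/Q),\qquad w(y)=\int\Psi(\mathbf x,y)\,d\mathbf x.$$
The Mellin transform of $w$ vanishes at $s=0$, which cancels the pole in Lemma 3.3. Moving the contour to $\Re s=-\sigma$ gives the term $X^nQ^{-\sigma}$. ∎

## 9. Proof of Theorem 1

We now assume the hypotheses of Theorem 1. For admissible $\Psi$, put
$$S(\Psi,Q)=\sum_{\mathbf x\ne0}\ \sum_{q\mid F(\mathbf x)}\Psi\Bigl(\frac{\mathbf x}X,\frac qQ\Bigr),\qquad\mathcal M(\Psi,Q)=X^n\sum_q\frac{\rho(q)}{q^n}\int\Psi\Bigl(\mathbf x,\frac qQ\Bigr)d\mathbf x.$$
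We prove the following more precise statement. When $d>2n$, it gives a smoothed level of distribution larger than the number of terms.

**Theorem 9.1.** *There is $\delta>0$ such that, for admissible $\Psi$ and $1\le Q\le X^{d/2}$,*
$$S(\Psi,Q)=\mathcal M(\Psi,Q)+O(\Omega^{O(1)}X^{n-\delta}).$$

*Proof of Theorem 1 assuming Theorem 9.1.* Let $\Omega$ be a small power of $X$. Choose a weight $0\le W\le1$, controlled by $\Omega^{O(1)}$ and supported on the points of $\mathcal R$ with $|F|\ge1/\Omega$. We may take $W=1$ at the points of $\mathcal R$ that have $|F|\ge2/\Omega$ and lie at distance at least $1/\Omega$ from the boundary.

The set $\mathcal R$ is convex, and $F$ is monic in $x_1$. So the part of $X\mathcal R$ where $W(\mathbf x/X)\ne1$ has volume $O(X^n\Omega^{-1/d})$, and contains $O(X^n\Omega^{-1/d})$ lattice points. Inserting $W(\mathbf x/X)$ on both sides of Theorem 1 therefore costs $O(X^{n+\varepsilon}\Omega^{-1/(2d)})$.

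Choose a smooth function $\upsilon$ on $(0,\infty)$ with $\upsilon(y)+\upsilon(1/y)=1$ and $\upsilon(y)=0$ for $y\ge2$. Then
$$\tau(N)=2\sum_{q\mid N}\upsilon(q/\sqrt N).$$
A smooth dyadic partition in $q$, with a fixed bump function $w$, produces the weights
$$W(\mathbf x)\,w(y)\,\upsilon\bigl(yQX^{-d/2}|F(\mathbf x)|^{-1/2}\bigr),\qquad 1\le Q\ll X^{d/2}.$$
They are admissible with parameter $\Omega^{O(1)}$. After a bounded rescaling of $y$, we may suppose that $Q\le X^{d/2}$. By Theorem 9.1, the weighted divisor sum is
$$2\int W(\mathbf x/X)\sum_q\frac{\rho(q)}{q^n}\,\upsilon\Bigl(\frac q{\sqrt{|F(\mathbf x)|}}\Bigr)d\mathbf x+O(\Omega^{O(1)}X^{n-\delta}).$$

By the symmetry of $\upsilon$, its Mellin transform is $1/s+O(|s|)$ near $0$, and it has no other pole. Lemma 3.3 gives
$$2\sum_q\frac{\rho(q)}{q^n}\,\upsilon(q/\sqrt N)=c_{-1}\log N+2c_0+O(N^{-\sigma/2}),$$
with $c_{-1}>0$. On the support of the weight, $|F(\mathbf x)|\ge X^d/\Omega$. Taking $\Omega$ to be a sufficiently small power of $X$ proves Theorem 1. ∎

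To pass from rational divisors to ideal divisors, we need one more estimate.

**Lemma 9.2.** *Suppose that $d\le5n/2$ and $1\le B\le X^{1/2}$. The number of nonzero $v\in L$ with $|v|\le X$ that are divisible by an ideal of squarefull norm greater than $B$ is*
$$O(X^{n+\varepsilon}B^{-1/(50d)}).$$

*Proof of Theorem 9.1 assuming Lemma 9.2.* If $Q\le X^{1/3}$, split $\mathbf x$ into classes modulo $q$ and use Lemma 3.4. The error is $O(\Omega^{O(1)}X^{n-1}Q^2)$, which is acceptable.

For larger $Q$, put $\Psi^\flat(\mathbf x,y)=\Psi(\mathbf x,y)-\Psi(\mathbf x,2y)$. This function is centred, and
$$S(\Psi^\flat,Q)=S(\Psi,Q)-S(\Psi,Q/2).$$
The same identity holds for $\mathcal M$. By telescoping, it suffices to show that
$$S(\Psi^\flat,Q),\ \mathcal M(\Psi^\flat,Q)\ll\Omega^{O(1)}X^{n-\delta}\qquad(X^{1/3}\le Q\le X^{d/2}).$$
For $\mathcal M$, this follows from Lemma 3.3 as in §8.

For $S$, define $g_s$ by
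$$\sum_{q\mid N\mathfrak v}q^{-s}=\sum_{\mathfrak{ab}\mid\mathfrak v}g_s(\mathfrak b)N\mathfrak a^{-s}.$$
Thus $g_s$ is the convolution of the left side with $\mu_K$ and $\mu_KN^{-s}$, where $\mu_K$ is the Möbius function on ideals. It follows that
$$g_s(\mathfrak b)=\sum_{k\mid N\mathfrak b}g(\mathfrak b,k)k^{-s},\qquad g(\mathfrak b,k)\ll N\mathfrak b^\varepsilon.$$
The function $g_s$ is multiplicative on ideals of coprime norms, and it vanishes on ideals of prime norm. It is therefore supported on ideals of squarefull norm.

Comparing coefficients, and using Lemma 9.2 with the divisor bound, we obtain
$$S(\Psi^\flat,Q)=\sum_{N\mathfrak b\le B}\ \sum_{k\mid N\mathfrak b}g(\mathfrak b,k)\,S_{\mathfrak b}(\Psi^\flat,Q/k)+O\bigl(\Omega^{O(1)}X^{n+\varepsilon}B^{-1/(50d)}\bigr)$$
for $B\le X^{1/6}$. Here $Q'=Q/k$ satisfies $X^{1/6}\le Q'\le X^{d/2}$.

Suppose that $d\ge2n$. Put $\delta_1=\frac12\min(1,\eta-d+2n)$, which is positive by (1.2). Use Proposition 8.1 if $Q'\le X^{n-\delta_1}$, and Proposition 7.2 otherwise. If $d<2n$, then $Q'\le X^{n-1/2}$ and Proposition 8.1 always applies. In every case,
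$$S_{\mathfrak b}(\Psi^\flat,Q')\ll(\Omega B)^{O(1)}X^{n-\delta}$$
for a fixed $\delta>0$. Taking $B$ to be a sufficiently small power of $X$ completes the proof. ∎

*Proof of Lemma 9.2.* Put $Z=B^{1/(2d)}$. We distinguish three cases.

*Case 1: the ideal involves only primes above $p\le Z$.* Choose such a divisor $\mathfrak b$ with $N\mathfrak b>B$ minimal. Removing one or two prime factors leaves an ideal of squarefull norm, so $N\mathfrak b\le BZ^{2d}\le X$. Each $\mathfrak b$ then has $O(\varrho(\mathfrak b)X^n)$ multiples $v$. By Lemma 3.3, the total is $O(X^nB^{-\sigma})$.

In the other two cases, $p^2\mid F(\mathbf x)$ for some prime $p>Z$. Let $\Delta(x_2,\dots,x_n)$ be the discriminant of $F$ as a polynomial in $x_1$. It is also the discriminant of the characteristic polynomial of $v$. It is not identically zero, by general position.

*Case 2: $p\mid\Delta$.* There are $O(X^{n-1})$ points with $\Delta=0$. For any other choice of $x_2,\dots,x_n$, there are $O(X^\varepsilon)$ choices of $p$, and then $O(X/Z+1)$ choices of $x_1$. The total is $O(X^{n+\varepsilon}/Z)$.

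*Case 3: $p\nmid\Delta$.* Now $\mathbb Z[v]$ is maximal at $p$. So $\mathfrak p=(p,v)$ has norm $p$ and is the only prime above $p$ dividing $v$. Hence $\mathfrak p^2\mid v$.

Suppose that $N\mathfrak p\asymp P^d$ and that a shortest nonzero vector $v_0$ of $L\cap\mathfrak p^2$ has $|v_0|\asymp P^2T$. We have $T\gg1$, and we may assume that $P^2T\ll X$. Each such $\mathfrak p$ accounts for $O((X/(P^2T))^n)$ vectors $v$.

To count these primes, write $\mathfrak{pc}=(\pi)$. Here $\mathfrak c$ is a fixed class representative and all conjugates of $\pi$ have size $\asymp P$. Then $v_0=\beta\pi^2$, where $\beta\in\mathfrak c^{-2}$ and $0<|\beta|\ll T$.

For fixed $\beta$, the map $\pi\mapsto\beta\pi^2$ on $\mathbb C^d$ is finite. So the condition $\beta\pi^2\in V$ defines a variety of dimension $n$ and bounded degree, which contains $O(P^n)$ of our $\pi$. With $x=n/d$, the number of primes is therefore
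$$\ll\min(P^d,\ T^dP^n)\le(P^d)^{1-x}(T^dP^n)^x.$$

They contribute $O\bigl(X^n(P^d)^{1-3x+x^2}\bigr)$ vectors $v$. We have $1-3x+x^2\le-1/25$ for $2/5\le x\le1$, and $P^d\gg Z$. Summing over dyadic $P$ and $T$ gives $O(X^{n+\varepsilon}Z^{-1/25})$, as required. ∎
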